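\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem*{corollary*}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bG}{\boldsymbol{\Gamma}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
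\newcommand{\dd}{\mathrm{d}}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Regularity of spectral laws via Gaussian integration by parts -- Application to random Toeplitz and Hankel matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the random matrix $\sum_x V_x u_x u_x^*$, where $(u_x)$ is a tight frame and the $V_x$ are independent standard Gaussian variables. Under a localization assumption on the frame, we prove that its mean spectral measure has a real analytic density, with bounds that do not depend on the dimension.

The main application is to the limiting spectral distribution of random symmetric Toeplitz matrices. Bryc, Dembo and Jiang conjectured that this law has a smooth density, and Sen and Vir\'ag proved that it has a bounded one. We settle the conjecture: the density is real analytic on the whole line. We also show that the Hankel limit law has a bounded density, which answers a question of Sen and Vir\'ag.

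The proof has parallels with the method of Herry, Malicet and Poly for the regularity of laws on the Wiener space. A commutator takes the place of the \emph{carr\'e du champ}. Its positivity comes from a further differentiation, and their \emph{sharp operator} controls the long-range cut-off that this differentiation requires.
\end{abstract}

\section*{Introduction}

\subsection*{Main contributions}

\subsubsection*{The spectral law of random Toeplitz matrices}
Let $(X_k)$ be independent and identically distributed real random variables, centred and with unit variance. The empirical spectral distributions of the matrices
\[
n^{-1/2}\,(X_{|j-k|})_{1\le j,k\le n}
\qquad\text{and}\qquad
n^{-1/2}\,(X_{j+k})_{1\le j,k\le n}
\]
converge almost surely to two probability measures $\gamma_T$ and $\gamma_H$, which do not depend on the law of the entries \cite{BDJ,HM}. These are the \emph{Toeplitz law} and the \emph{Hankel law}. They are described by their moments, and no formula for their densities is known. It was conjectured in \cite{BDJ} that $\gamma_T$ has a smooth density; see also the introduction of \cite{SV11}. Our main result proves more.

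\begin{theoremintro}[Theorem \ref{th:toeplitz}]\label{thA}
The Toeplitz law $\gamma_T$ has a density $\rho_T$ that is real analytic on $\R$. Moreover, let $\rho_n$ be the density of the mean spectral measure of the normalized $n\times n$ Hermitian Toeplitz matrix with complex Gaussian entries. Then $\rho_n^{(k)}\to\rho_T^{(k)}$ locally uniformly, for every $k\ge0$.
\end{theoremintro}

In particular, the mean number of eigenvalues follows the limit law on every scale, however small.

\begin{corollary*}
The support of $\gamma_T$ is $\R$. If $(I_n)$ are intervals of positive length that shrink to a point $E$, then the expected number of eigenvalues of the Gaussian matrix of Theorem \ref{thA} in $I_n$ is $n|I_n|(\rho_T(E)+o(1))$.
\end{corollary*}

\begin{proof}
The zeros of a non-zero analytic function are isolated, which gives the first claim. The expected number in the second claim equals $n\int_{I_n}\rho_n$, and $\rho_n$ converges uniformly near $E$ to the continuous function $\rho_T$.
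\end{proof}

\subsubsection*{A dimension-free estimate for Gaussian frame matrices}
Let $\X$ be a finite set. A family $(u_x)_{x\in\X}$ in a finite-dimensional Hilbert space $\mathfrak h$ is a \emph{tight frame} if $\sum_x\kb{u_x}{u_x}=1$. Given independent standard Gaussian variables $(V_x)$, we set
\[
H:=\sum_{x\in\X}V_x\,\kb{u_x}{u_x}.
\]
Gaussian Toeplitz matrices have this form, with a frame of plane waves. The Gram matrix of that frame decays only like $1/|x-y|$. We therefore ask for decay against auxiliary test vectors, and make no assumption on the Gram matrix.

\begin{assumption}\label{ass}
There are a constant $M\ge1$, weights $w_{xy}=w_{yx}\in(0,1]$ and vectors $\theta_x\in\mathfrak h$ such that, for all $x,y\in\X$,
\[
\sum_{z\in\X}w_{xz}\le M,\qquad \langle\theta_x,u_x\rangle=1,\qquad |\langle\theta_x,u_y\rangle|\le Mw_{xy}^2 .
\]
\end{assumption}

\begin{theoremintro}[Theorem \ref{th:main}]\label{thB}
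Under Assumption \ref{ass}, for every $E_0>0$ there is $\kappa>0$, depending only on $M$ and $E_0$, such that $z\mapsto\E[(H-z)^{-1}]$ extends holomorphically from the upper half-plane to $\{|\re z|<E_0,\ \im z>-\kappa\}$, where its norm is at most $1/\kappa$.
\end{theoremintro}

\subsubsection*{The spectral law of random Hankel matrices}
Hankel matrices do not depend monotonically on their Fourier variables, and Theorem \ref{thB} does not apply to them. A first-order argument is enough for absolute continuity, which was left open in \cite{SV11}.

\begin{theoremintro}[Theorem \ref{th:hankel}]\label{thC}
The Hankel law $\gamma_H$ has a density bounded by $\sqrt{8/\pi}$.
\end{theoremintro}

We do not prove any smoothness for the density of $\gamma_H$.

\subsection*{Motivations and related works}

\subsubsection*{Toeplitz and Hankel matrices}
The existence of the two limit laws was a question of Bai \cite{Bai}. It was answered by Bryc, Dembo and Jiang \cite{BDJ}, and independently, for Toeplitz matrices, by Hammond and Miller \cite{HM}. The closest earlier result is due to Sen and Vir\'ag \cite{SV11}, who proved that $\gamma_T$ has a density bounded by $8$. They embed the Toeplitz matrix in a circulant one, which turns it into a compressed diagonal Gaussian matrix (see also \cite{SV13}), and then use spectral averaging. We start from the same representation. To our knowledge, even the continuity of the density was not known, and we have not found a proof of the absolute continuity of $\gamma_H$ in the literature.

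\subsubsection*{Regularity of mean spectral measures}
Spectral averaging goes back to Wegner \cite{Wegner}. It integrates one variable at a time and yields a bounded density. The classical results on higher regularity for random Schr\"odinger operators use transfer matrices \cite{ST}, large disorder \cite{CFS,BCKP}, or exponential localization \cite{DKM}. These tools do not seem to apply to Toeplitz matrices, which have long-range couplings and no small parameter.

We use instead the positive commutator method of Mourre \cite{Mourre}, in its analytic form \cite{AC,EMR}. Duerinckx and Shirley \cite{DS} developed Mourre theory on the probability space, with conjugate operators taken from Malliavin calculus, and obtained decay of time correlations on the kinetic time scale at weak disorder. Here the conjugate operator has to annihilate the constants and have a strictly positive commutator.

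\subsubsection*{Regularity of laws on the Wiener space}
Iterated integration by parts shows that a smooth Gaussian functional $F$ has a smooth law when its carr\'e du champ $\Gamma(F,F)$ is positive enough. Herry, Malicet and Poly \cite{HMP1,HMP2} found a way to verify this in large dimension. Following Bouleau \cite{Bouleau}, they differentiate $F$ along an independent Gaussian vector $G$. The result $\sharp_GF$ satisfies
\[
\E_G\big[\ee^{\ii\sharp_GF}\big]=\ee^{-\Gamma(F,F)/2},
\]
so that an exponential of a sum of squares becomes an average of exponentials of linear forms. They then differentiate again, and obtain positivity from the off-diagonal part of the second derivative. We borrow the first idea to control a cut-off, and our positivity argument resembles the second. Their theorems concern scalar functionals, and we do not use them.

\subsection*{Outline of the proof and of our construction}

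\subsubsection*{A commutator in place of the carr\'e du champ}
View $H$ as a multiplication operator $\bH$ on $\mathfrak h$-valued Gaussian functionals. Integration by parts corresponds to a self-adjoint operator $\A$ on the Wiener space, and the carr\'e du champ to $\ii[\A,\bH]$. Shifting all the $V_x$ together gives $\ii[\A,\bH]=1$, but each integration by parts then costs $\|\A\one\|\asymp|\X|^{1/2}$. We look instead for an operator with $\A\one=0$, for which the cost is zero. By Proposition \ref{pr:deformation}, it suffices that its commutator be positive near a given energy and that its iterated commutators grow at most factorially.

\subsubsection*{Positivity at one site}
For a single Gaussian variable, we find an operator that annihilates $\one$ and whose commutator is almost positive, with a gain on the functions orthogonal to $\one$ (Proposition \ref{pr:onesite}). By duality, this amounts to Loewner's theorem \cite{Loewner} that an operator monotone function on the whole line is affine. The gain vanishes when the component $\psi_x=\langle u_x,\Psi\rangle$ of a state $\Psi$ does not depend on $V_x$.

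\subsubsection*{Differentiating once more}
To treat such states, we differentiate the eigenvalue equation with respect to $V_x$. This bounds $\psi_x$ by off-diagonal terms, which measure how the components $\psi_y$, $y\ne x$, depend on $V_x$ (Lemma \ref{le:coercive}). A two-site term in $\A$ produces these quantities in the commutator (Lemma \ref{le:gain}).

\subsubsection*{The sharp operator as a cut-off}
The eigenvalue equation at $x$ involves all the variables $V_y$, and these are unbounded. We tame them with a cut-off $\Theta_x$, the exponential of a weighted sum of squares over all sites. This cut-off must itself enter $\A$, and it is not a norm-summable combination of local operators. Writing $\Theta_x=\E_G[\ee^{\ii\sharp_x}]$, with $\sharp_x$ a sum of one-site operators, restores locality and gives the factorial bounds (Lemma \ref{le:iterated}).

\tableofcontents

\section{Reminders and notations}

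\subsection{Linear algebra}
Scalar products are antilinear in the first variable, and $\ad_LO:=[L,O]=LO-OL$. Let $\mathcal K$ be a Hilbert space. The \emph{components} of $\Psi\in\mathfrak h\otimes\mathcal K$ are $\psi_x:=\langle u_x,\Psi\rangle\in\mathcal K$. Since the frame is tight,
\[
\Psi=\sum_xu_x\otimes\psi_x,\qquad\|\Psi\|^2=\sum_x\|\psi_x\|^2 .
\]
Given bounded operators $O_x$ on $\mathcal K$, the operator $\mathbf O=\sum_x\kb{u_x}{u_x}\otimes O_x$ satisfies
\begin{equation}\label{eq:frame}
\langle\Psi',\mathbf O\Psi\rangle=\sum_x\langle\psi'_x,O_x\psi_x\rangle,\qquad\|\mathbf O\|\le\max_x\|O_x\| .
\end{equation}

\subsection{The Wiener space}

\subsubsection{Operators at one site}
Let $\mu$ be the standard Gaussian measure on $\R$. In $L^2(\mu)$, we write $\one$ for the constant function, and $v$ both for the identity function and for multiplication by it. Define
\[
p:=-\ii\Big(\frac{\dd}{\dd v}-\frac v2\Big),\qquad P:=\kb\one\one,\qquad Q:=1-P,
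\]
\[
h:=\frac\ii2\big(\kb v\one-\kb\one v\big),\qquad Y:=QvQ=v-\kb v\one-\kb\one v .
\]
These operators are self-adjoint, and direct computation gives
\begin{equation}\label{eq:basic}
\ii[p,v]=1,\qquad QpQ=p-h,\qquad P\,\ii[h,v]\,P=P,\qquad PvP=0,\qquad\|v-Y\|=1 .
\end{equation}
An operator is \emph{elementary} if it is a finite linear combination of $1$, $p$, $v$ and operators $\kb fg$ with $f$ and $g$ polynomials.

\begin{lemma}\label{le:elementary}
Given finitely many elementary operators, there is $C$ such that, for $k\ge1$, any choice of $\ell_0,\dots,\ell_k$ among them satisfies $\|\ad_{\ell_k}\cdots\ad_{\ell_1}\ell_0\|\le C^kk^{k/2}$.
\end{lemma}

\begin{proof}
Expand by multilinearity. A nested commutator involving only $1$, $p$ and $v$ is a scalar of modulus at most $1$. Any other one is a sum of $2^k$ words of the form $W\kb fgW'$, of norm $\|Wf\|\,\|W'^*g\|$. Let $d$ bound the degrees of the polynomials involved. On polynomials of degree at most $j$, the operators $p$ and $v$ have norm at most $2\sqrt{j+1}$ and raise the degree by at most one. The rank-one factors are bounded and produce polynomials of degree at most $d$. Each word thus has norm at most $C^k(k+d)^{k/2}$.
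\end{proof}

\subsubsection{Operators at several sites}
On $L^2(\mu^\X)$, we write $\ell_x$ for the one-site operator $\ell$ acting on the variable $v_x$. Thus $P_x$ is integration with respect to $v_x$. We put $\bp:=\sum_xp_x$.

Let $\Sch$ be the space of functions $F$ such that $F\ee^{-|v|^2/4}$ is a Schwartz function. All commutators are computed on $\Sch$, which is invariant under elementary operators. It is also invariant under $\ee^{\ii tY_x}$, with seminorms that grow polynomially in $t$. Indeed, Duhamel's formula, applied twice, shows that $\ee^{\ii tY}-\ee^{\ii tv}$ has a Schwartz kernel after conjugation by $\ee^{-v^2/4}$.

On $\mathfrak h\otimes L^2(\mu^\X)$, consider the self-adjoint multiplication operator
\[
\bH:=\sum_x\kb{u_x}{u_x}\otimes v_x .
\]
The space $\mathfrak h\otimes\Sch$ is a core for $\bH$ and for $\bp$. With the isometry $J\varphi:=\varphi\otimes\one$, we have
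\begin{equation}\label{eq:J}
\E[(H-z)^{-1}]=J^*(\bH-z)^{-1}J,\qquad \ee^{\ii t\bp}\,\bH\,\ee^{-\ii t\bp}=\bH+t .
\end{equation}

\subsection{Rigidity of Loewner kernels}
The next lemma is a form of the classical criterion for matrix monotonicity of order two \cite{Loewner,Donoghue}. We include the proof.

\begin{lemma}\label{le:loewner}
Let $\varphi$ be a locally square-integrable function from $\R$ to a separable real Hilbert space, and let $U\in L^1_{\mathrm{loc}}(\R)$. Assume that $(s-t)\langle\varphi(s),\varphi(t)\rangle=U(s)-U(t)$ for almost every $(s,t)$. Then $\varphi$ is almost everywhere constant.
\end{lemma}

\begin{proof}
Take a smooth probability density $\chi$ with compact support, and set
\[
W(s):=\int U(s+\xi)\chi(\xi)\,\dd\xi,\qquad L(s,t):=\int\langle\varphi(s+\xi),\varphi(t+\xi)\rangle\chi(\xi)\,\dd\xi .
\]
The kernel $L$ is continuous and positive semi-definite, and $(s-t)L(s,t)=W(s)-W(t)$. Hence $L(s,t)=\int_0^1W'(as+(1-a)t)\,\dd a$ is smooth. On the diagonal,
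\[
L=W',\qquad\partial_sL=\partial_tL=W''/2,\qquad\partial_s\partial_tL=W'''/6 ,
\]
and positivity gives $2W'W'''\ge3(W'')^2$.

If $W'$ vanishes at some point $s$, then $L(s,\cdot)=0$ by the Cauchy--Schwarz inequality, so $W$ is constant. Otherwise $W'>0$, and the inequality above says that $(W')^{-1/2}$ is concave. A positive concave function on $\R$ is constant. In both cases $L$ is constant, so that
\[
\int\|\varphi(s+\xi)-\varphi(t+\xi)\|^2\chi(\xi)\,\dd\xi=L(s,s)+L(t,t)-2L(s,t)=0
\]
for all $s$ and $t$. The claim follows.
\end{proof}

\subsection{The moments of the Toeplitz law}
By \cite{BDJ}, the odd moments of $\gamma_T$ vanish, and
\begin{equation}\label{eq:moments}
\int E^{2k}\,\gamma_T(\dd E)=\lim_{n\to\infty}n^{-k-1}\sum_\pi\#\big\{j\in\{1,\dots,n\}^{2k}:\ j_s-j_{s+1}=j_{t+1}-j_t\ \text{ for all }\{s,t\}\in\pi\big\}.
\end{equation}
Here $\pi$ ranges over the pairings of $\{1,\dots,2k\}$, and $j_{2k+1}=j_1$. This moment is at most $(2k-1)!!$, so $\gamma_T$ is determined by its moments.

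\section{Regularity of the mean spectral measure}

\subsection{Regularity from positivity of a commutator}
We first adapt the deformation argument of \cite{AC,EMR} to a conjugate operator that annihilates the constants.

\begin{proposition}\label{pr:deformation}
Let $\A=\sigma\bp+\Phi$, where $\sigma\ge0$ and $\Phi$ is a bounded self-adjoint operator on $L^2(\mu^\X)$ that preserves $\Sch$. Put $\bG:=\ii[\A,\bH]$. Assume that $\A\one=0$ and that, for some $K\ge1$, $\alpha\in(0,1]$ and $E_0>0$,
\begin{align}
&\|\ad_\A^kv_x\|+\|[\bp,\ad_\A^kv_x]\|\le K^kk!,&&k\ge1,\ x\in\X,\label{eq:analytic}\\
&\langle\Psi,\bG\Psi\rangle\ge\alpha\|\Psi\|^2-\|(\bH-E)\Psi\|^2,&&|E|\le E_0,\ \Psi\in\operatorname{Dom}\bH.\label{eq:mourre}
\end{align}
Then the conclusion of Theorem \ref{thB} holds, with $\kappa$ depending only on $K$ and $\alpha$.
\end{proposition}

\begin{proof}
By \eqref{eq:frame} and \eqref{eq:analytic}, for $0\le\varepsilon\le1/(2K)$ we may define
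\[
\bH_\varepsilon:=\bH+\sum_{k\ge1}\frac{\varepsilon^k}{k!}\ad_\A^k\bH
\]
on $\operatorname{Dom}\bH$. With $C:=2K^2$, we have
\begin{equation}\label{eq:taylor}
\|\bH_\varepsilon-\bH\|\le C\varepsilon,\qquad\|\bH_\varepsilon-\bH+\ii\varepsilon\bG\|\le C\varepsilon^2,\qquad\partial_\varepsilon\bH_\varepsilon=[\A,\bH_\varepsilon].
\end{equation}

\emph{Integration by parts.} Fix $z$ with $\im z>C$, and let $\mathbf R_\varepsilon:=(\bH_\varepsilon-z)^{-1}$. The operator $\bH_\varepsilon-\bH$ has a bounded commutator with $\bp$. By \eqref{eq:J} and the resolvent identity, $t\mapsto\ee^{\ii t\bp}\mathbf R_\varepsilon\ee^{-\ii t\bp}$ is then strongly differentiable. Hence $\mathbf R_\varepsilon$ preserves $\operatorname{Dom}\bp$, and $[\bp,\mathbf R_\varepsilon]=-\mathbf R_\varepsilon[\bp,\bH_\varepsilon]\mathbf R_\varepsilon$. The same identity holds for $\Phi$, which has a bounded commutator with $\bH$ on a core and therefore preserves $\operatorname{Dom}\bH$. By \eqref{eq:taylor}, we get $\partial_\varepsilon\mathbf R_\varepsilon=[\A,\mathbf R_\varepsilon]$ on $\operatorname{Dom}\bp$. Since $\A J=0$, the matrix $J^*\mathbf R_\varepsilon J$ does not depend on $\varepsilon$. Thus
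\begin{equation}\label{eq:invariance}
\E[(H-z)^{-1}]=J^*(\bH_\varepsilon-z)^{-1}J,\qquad\im z>C .
\end{equation}

\emph{A resolvent bound.} Fix $\varepsilon\in(0,1/(2K)]$ with $C\varepsilon+16C^2\varepsilon^2<\alpha/2$, and set $\kappa:=\varepsilon\alpha/4$. Let $z=E+\ii\eta$ with $|E|\le E_0$ and $\eta\ge-\kappa$. Suppose that a unit vector $\Psi\in\operatorname{Dom}\bH$ satisfies $\|(\bH_\varepsilon-z)\Psi\|<\kappa$. Taking the imaginary part of $\langle\Psi,(\bH_\varepsilon-z)\Psi\rangle$ and using \eqref{eq:taylor}, we find
\[
|\eta|\le\kappa+C\varepsilon\le2C\varepsilon,\qquad \eta+\varepsilon\langle\Psi,\bG\Psi\rangle\le\kappa+C\varepsilon^2 .
\]
The first inequality gives $\|(\bH-E)\Psi\|\le4C\varepsilon$, so $\langle\Psi,\bG\Psi\rangle\ge\alpha-16C^2\varepsilon^2$ by \eqref{eq:mourre}. The second one then gives $\alpha/2\le C\varepsilon+16C^2\varepsilon^2$, a contradiction.

Hence $\bH_\varepsilon-z$ is bounded below by $\kappa$ on a connected region that meets the resolvent set of $\bH_\varepsilon$. The whole region therefore lies in the resolvent set, and the resolvent has norm at most $1/\kappa$ there. The right-hand side of \eqref{eq:invariance} is the required extension.
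\end{proof}

\subsection{Positivity at one site}
Let $\mathcal C$ be the convex cone of operators $b=sp+\beta$ on $L^2(\mu)$ such that $b\one=0$, where $s\ge0$ and $\beta$ is self-adjoint, of finite rank, with range consisting of polynomials. For $b\in\mathcal C$, the operator $\ii[b,v]=s+\ii[\beta,v]$ is bounded and self-adjoint, and $\langle\one,\ii[b,v]\one\rangle=0$. It therefore cannot be strictly positive. The next result shows that the constants are the only obstruction.

\begin{proposition}\label{pr:onesite}
For every $\varepsilon>0$, there is $b\in\mathcal C$ such that $\ii[b,v]\ge Q-\varepsilon$.
\end{proposition}

\begin{proof}
Suppose not. Then the convex set $\{\ii[b,v]-Q+\varepsilon:b\in\mathcal C\}$ misses the open cone of positive invertible operators. By the Hahn--Banach theorem, there is a positive linear functional $\omega$ on the bounded operators, with $\omega(1)=1$, that is non-positive on this set. Since $\mathcal C$ is a cone containing $0$,
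\begin{equation}\label{eq:state}
\omega(Q)\ge\varepsilon,\qquad\omega(\ii[b,v])\le0\quad\text{for all }b\in\mathcal C .
\end{equation}
On compact operators, $\omega$ is given by a positive operator of trace at most one. That is, $\omega(O)=\sum_j\langle\varphi_j,O\varphi_j\rangle$ for compact $O$, where $\varphi=(\varphi_j)\in L^2(\mu;\ell^2)$ and $c:=\|\varphi\|^2\le1$.

Let $f$ and $g$ be polynomials with mean zero. The operators $\pm(\kb fg+\kb gf)$ belong to $\mathcal C$, also when $f$ is replaced by $\ii f$. By \eqref{eq:state}, it follows that $\omega([\kb fg,v])=0$, which reads
\[
\iint f(s)\overline{g(t)}\,k(s,t)\,\mu(\dd s)\mu(\dd t)=0,\qquad k(s,t):=(s-t)\langle\varphi(s),\varphi(t)\rangle .
\]
The function $k$ lies in $L^{3/2}(\mu\otimes\mu)$, and polynomials are dense in $L^3(\mu\otimes\mu)$. So $k$ is the sum of a function of $s$ and a function of $t$. Its real part is antisymmetric, and hence equals $U(s)-U(t)$ for some $U\in L^1(\mu)$. Lemma \ref{le:loewner}, applied in $\ell^2$ viewed as a real Hilbert space, shows that $\varphi$ is constant. Thus $\omega(O)=c\langle\one,O\one\rangle$ for compact $O$.

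Finally, take $b=QpQ=p-h\in\mathcal C$. By \eqref{eq:basic}, $\omega(\ii[b,v])=1-\omega(\ii[h,v])=1-c$. By \eqref{eq:state}, this forces $c=1$. Then $\omega(Q)=1-\omega(P)=0$, which contradicts \eqref{eq:state}.
\end{proof}

\subsection{Regularity for Gaussian frame matrices}
From now on, Assumption \ref{ass} is in force.

\begin{theorem}\label{th:main}
For every $E_0>0$, there is $\kappa=\kappa(M,E_0)>0$ such that $\E[(H-z)^{-1}]$ extends holomorphically to $\{|\re z|<E_0,\ \im z>-\kappa\}$, with norm at most $1/\kappa$.
\end{theorem}

We prove it by constructing an operator $\A$ to which Proposition \ref{pr:deformation} applies.

\subsubsection{The sharp operator and the cut-off}
Let $(G_y)$ be auxiliary independent standard Gaussian variables, and write $\E_G$ for the expectation over them. Define
\[
\sharp_x:=\sum_{y\ne x}w_{xy}G_yY_y,\qquad\Theta_x:=\exp\Big(-\frac12\sum_{y\ne x}w_{xy}^2Y_y^2\Big).
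\]
In the terminology of \cite{HMP1}, $\sharp_x$ is the sharp derivative of the quadratic form $\frac12\sum_{y\ne x}w_{xy}t_y^2$, evaluated at $t_y=Y_y$, and the sum in $\Theta_x$ is the carr\'e du champ of this form. As the $Y_y$ commute, the Fourier--Laplace identity holds:
\begin{equation}\label{eq:FL}
\Theta_x=\E_G\big[\ee^{\ii\sharp_x}\big].
\end{equation}
Together with Duhamel's formula, it gives, for a continuous operator $O$ on $\Sch$,
\begin{equation}\label{eq:duhamel}
[\Theta_x,O]=\ii\sum_{y\ne x}w_{xy}\int_0^1\E_G\Big[G_y\,\ee^{\ii t\sharp_x}\,[Y_y,O]\,\ee^{\ii(1-t)\sharp_x}\Big]\dd t .
\end{equation}
We have $0\le\Theta_x\le1$ and $\Theta_x\one=\one$. By the spectral theorem and \eqref{eq:basic},
\begin{equation}\label{eq:tame}
\|\Theta_xv_y\|\le\|\Theta_xY_y\|+1\le w_{xy}^{-1}+1,\qquad y\ne x .
\end{equation}
Finally, we set
\[
R_x:=1-\Theta_x+\sum_{y\ne x}w_{xy}Q_y .
\]
This operator satisfies $0\le R_x\le1+M$ and $R_x\one=0$. It does not act on the variable $v_x$, and it commutes with every $P_y$.

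\subsubsection{Differentiating the eigenvalue equation}
The positivity that we are going to obtain is measured by the form
\[
\mathcal E(\Psi):=\sum_x\langle\psi_x,(Q_x+R_x)\psi_x\rangle .
\]
It controls the full norm on approximate eigenfunctions.

\begin{lemma}\label{le:coercive}
There is $C_0=C_0(M,E_0)\ge1$ such that, for $|E|\le E_0$ and $\Psi\in\operatorname{Dom}\bH$,
\[
\|\Psi\|^2\le C_0\big(\mathcal E(\Psi)+\|(\bH-E)\Psi\|^2\big).
\]
\end{lemma}

\begin{proof}
By density, we may take $\Psi\in\mathfrak h\otimes\Sch$. Let $\Xi:=(\bH-E)\Psi$, with components $\xi_y$, and let $r_x:=\langle\theta_x,\Xi\rangle$. On the one hand, $r_x=\sum_y\langle\theta_x,u_y\rangle\xi_y$, so Schur's test gives $\sum_x\|r_x\|^2\le M^4\|\Xi\|^2$. On the other hand, $\Xi=\sum_yu_y\otimes(v_y-E)\psi_y$, so that
\begin{equation}\label{eq:eigen}
r_x=(v_x-E)\psi_x+\sum_{y\ne x}\langle\theta_x,u_y\rangle(v_y-E)\psi_y .
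\end{equation}
Consider the averaged derivative $D_xF:=P_x(\partial_{v_x}F)=P_x(v_xF)$. It commutes with $v_y$ for $y\ne x$, and
\[
\|D_xF\|\le\|Q_xF\|,\qquad\|D_x(v_xF)-P_xF\|=\|P_x((v_x^2-1)F)\|\le\sqrt2\,\|Q_xF\| .
\]
Apply $\Theta_xD_x$ to \eqref{eq:eigen}. By \eqref{eq:tame} and Assumption \ref{ass},
\[
\|\Theta_xP_x\psi_x\|\le\|r_x\|+(\sqrt2+E_0)\|Q_x\psi_x\|+M(2+E_0)\sum_{y\ne x}w_{xy}\|Q_x\psi_y\| .
\]
By the Cauchy--Schwarz inequality, the square of the last sum is at most $M\sum_{y\ne x}w_{xy}\|Q_x\psi_y\|^2$. Since the weights are symmetric, summing over $x$ gives
\[
\sum_x\|\Theta_xP_x\psi_x\|^2\le C\big(\mathcal E(\Psi)+\|\Xi\|^2\big),\qquad C=C(M,E_0).
\]
To conclude, write $\psi_x=\Theta_xP_x\psi_x+\Theta_xQ_x\psi_x+(1-\Theta_x)\psi_x$, and use $(1-\Theta_x)^2\le1-\Theta_x\le R_x$.
\end{proof}

\subsubsection{The conjugate operator}
For $m>0$ and $b=sp+\beta\in\mathcal C$, define
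\begin{equation}\label{eq:A}
\A:=m\sum_xb_x+\sum_xh_xR_x .
\end{equation}
Since $h_x$ and $R_x$ commute, $\A$ has the form required in Proposition \ref{pr:deformation}, with $\sigma=ms$. Moreover, $\A\one=0$. The second sum shifts the variable $v_x$ only when the state depends on the other variables, or when these are large.

\begin{lemma}\label{le:gain}
For every $\delta>0$, there are $m$ and $b$, depending only on $M$ and $\delta$, such that
\[
\ii[\A,v_x]\ge Q_x+R_x-2\delta,\qquad x\in\X .
\]
\end{lemma}

\begin{proof}
We have $\ii[\A,v_x]=m\,\ii[b_x,v_x]+R_x+Z_x$, with the self-adjoint operator
\[
Z_x:=\big(\ii[h_x,v_x]-1\big)R_x+\sum_{y\ne x}h_y\,\ii[R_y,v_x].
\]
By \eqref{eq:duhamel}, for $y\ne x$ we have $\|[R_y,v_x]\|\le w_{xy}\big(\|[Y,v]\|+\|[Q,v]\|\big)$. Hence $\|Z_x\|\le C_1$, where $C_1$ depends only on $M$.

Next, $P_xZ_xP_x=0$. For the first term of $Z_x$, this follows from \eqref{eq:basic}. For the others, $h_y$ and $R_y$ commute with $P_x$, and $P_x[R_y,v_x]P_x=[R_y,P_xv_xP_x]=0$. Therefore $Z_x=Q_xZ_x+P_xZ_xQ_x$, and
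\[
\langle F,Z_xF\rangle\ge-2C_1\|Q_xF\|\,\|F\|\ge-\delta\|F\|^2-C_1^2\delta^{-1}\|Q_xF\|^2 .
\]
Take $m:=1+C_1^2/\delta$, and let $b$ be given by Proposition \ref{pr:onesite} with $\varepsilon=\delta/m$. Then $m\,\ii[b_x,v_x]\ge mQ_x-\delta$, and the claim follows.
\end{proof}

\subsubsection{Controlling the iterated commutators}

\begin{lemma}\label{le:iterated}
The operator \eqref{eq:A} satisfies \eqref{eq:analytic}, with $K$ depending only on $M$, $m$ and $b$.
\end{lemma}

\begin{proof}
We use majorant series. Write $\preceq$ for the coefficientwise order on formal power series in $r$ with coefficients in $[0,\infty]$. Let $\mathcal L$ be the family of operators $p_y,\beta_y,h_y,Q_y,Y_y$, for $y\in\X$. For a continuous operator $O$ on $\Sch$, set
\[
\M(O):=\sum_{k\ge0}\frac{r^k}{k!}\sum_{L_1,\dots,L_k\in\mathcal L}\|\ad_{L_1}\cdots\ad_{L_k}O\| .
\]
The map $\M$ is subadditive. With a prime denoting the derivative in $r$, the Leibniz rule and the definition give
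\begin{equation}\label{eq:majorant}
\M(O_1O_2)\preceq\M(O_1)\M(O_2),\qquad\sum_{L\in\mathcal L}\M(\ad_LO)=\M(O)' .
\end{equation}
Call a series \emph{admissible} if it has non-negative coefficients, converges for every $r$, and depends only on $M$, $m$ and $b$. Operators at distinct sites commute. So, by Lemma \ref{le:elementary}, the series $\M(v_y)'$, $\M(Y_y)'$, $\M(h_y)$ and $\M(Q_y)$ are admissible. Let $F$ be the primitive of $\M(Y_y)'$ that vanishes at $0$.

\emph{The exponentials.} Let $S_x:=\sum_{y\ne x}w_{xy}|G_y|$, so that $\M(\sharp_x)'\preceq S_xF'$. Put $e_t:=\M(\ee^{\ii t\sharp_x})$ for $t\ge0$. Duhamel's formula reads
\[
\ad_L\ee^{\ii t\sharp_x}=\ii\int_0^t\ee^{\ii a\sharp_x}(\ad_L\sharp_x)\,\ee^{\ii(t-a)\sharp_x}\,\dd a .
\]
With \eqref{eq:majorant}, it yields $e_t'\preceq S_xF'\int_0^te_ae_{t-a}\,\dd a$, and $e_t$ has constant term $1$. The series $\exp(tS_xF)$ satisfies the same relation with equality. Induction on the coefficients gives
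\begin{equation}\label{eq:exp}
\M(\ee^{\ii t\sharp_x})\preceq\exp(tS_xF).
\end{equation}

\emph{The cut-off.} Let $G$ be a standard Gaussian variable. By the inequalities of Minkowski and H\"older, $\E[S_x^j]\le M^j\E[|G|^j]$ and $\E[|G_y|S_x^j]\le M^j\E[|G|^{j+1}]$. The series
\[
F_1:=\E\big[(1+|G|)\exp(M|G|F)\big]
\]
is admissible. By \eqref{eq:FL}, \eqref{eq:duhamel} and \eqref{eq:exp},
\[
\M(\Theta_x)\preceq F_1,\qquad\M([\Theta_x,O])\preceq F_1\sum_{y\ne x}w_{xy}\M(\ad_{Y_y}O).
\]
Hence $\M(R_x)$ is bounded by an admissible series. Summing over $x$ and using \eqref{eq:majorant}, we also get
\[
\sum_x\M([R_x,O])\preceq M(1+F_1)\,\M(O)' .
\]

\emph{Conclusion.} We have $[h_xR_x,O]=[h_x,O]R_x+h_x[R_x,O]$. The preceding bounds and \eqref{eq:majorant} thus provide an admissible series $\Lambda$ such that
\[
\M(\ad_\A O)\preceq\Lambda\,\M(O)' .
\]
Choose $C$ with $\Lambda\preceq C(1-r)^{-1}$ and $\M(v_x)'\preceq C(1-r)^{-2}$. By induction on $k\ge1$,
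\[
\M(\ad_\A^kv_x)\preceq C^{k+1}(2k-1)!!\,(1-r)^{-2k-1}.
\]
The left-hand side of \eqref{eq:analytic} is at most the sum of the first two coefficients of this series. Since $(2k-1)!!\le2^kk!$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $C_0$ be given by Lemma \ref{le:coercive}, and set $\delta:=1/(4C_0)$. Define $\A$ by \eqref{eq:A}, with $m$ and $b$ from Lemma \ref{le:gain}. By \eqref{eq:frame} and these two lemmas, for $|E|\le E_0$ and $\Psi\in\operatorname{Dom}\bH$,
\[
\langle\Psi,\bG\Psi\rangle\ge\mathcal E(\Psi)-2\delta\|\Psi\|^2\ge2\delta\|\Psi\|^2-\|(\bH-E)\Psi\|^2 .
\]
This is \eqref{eq:mourre} with $\alpha=2\delta$, and \eqref{eq:analytic} holds by Lemma \ref{le:iterated}. Both $\alpha$ and $K$ depend only on $M$ and $E_0$. We conclude with Proposition \ref{pr:deformation}.
\end{proof}

\begin{remark}
The operator $b$ comes from a separation argument, so the proof gives no explicit value for $\kappa$. We also do not claim that $\kappa$ can be chosen independently of $E_0$.
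\end{remark}

\section{Examples and applications}

\subsection{Toeplitz matrices}

\subsubsection{The frame of plane waves}
Let $n\ge2$, $N:=2n$, $\X:=\mathbb Z/N\mathbb Z$ and $\mathfrak h:=\mathbb C^n$. The vectors
\[
u_x:=N^{-1/2}\big(\ee^{2\pi\ii jx/N}\big)_{1\le j\le n},\qquad x\in\X,
\]
form a tight frame. The matrix $T_n:=\sqrt2\,H$ has entries $t_{j-k}$, where
\[
t_a:=\frac{\sqrt2}N\sum_xV_x\,\ee^{2\pi\ii ax/N}.
\]
These variables are jointly Gaussian, with $t_{-a}=\overline{t_a}$, and
\begin{equation}\label{eq:cov}
\E[t_at_b]=\frac1n\,1_{\{a+b=0\}},\qquad|a|,|b|<n .
\end{equation}
So $T_n$ is the normalized Hermitian Toeplitz matrix with independent complex Gaussian entries above the diagonal and a real Gaussian entry on it.

\begin{lemma}\label{le:planewaves}
This frame satisfies Assumption \ref{ass}, with $M$ independent of $n$.
\end{lemma}

\begin{proof}
Let $\phi$ be a smooth $1$-periodic function that is positive on $(0,1/2)$ and zero on $[1/2,1]$. Then $\Sigma:=\sum_{j=1}^n\phi(j/N)\ge cN$, with $c>0$ independent of $n$. Set
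\[
\theta_x:=\Sigma^{-1}N^{1/2}\big(\phi(j/N)\,\ee^{2\pi\ii jx/N}\big)_{1\le j\le n},
\]
so that
\[
\langle\theta_x,u_y\rangle=\Sigma^{-1}\sum_{j\in\mathbb Z/N\mathbb Z}\phi(j/N)\,\ee^{2\pi\ii j(y-x)/N}.
\]
This equals $1$ for $y=x$. Let $|x-y|$ be the distance in $\mathbb Z/N\mathbb Z$. The fourth differences of $j\mapsto\phi(j/N)$ are $O(N^{-4})$, and $|1-\ee^{2\pi\ii(y-x)/N}|\ge4|x-y|/N$. Four summations by parts give $|\langle\theta_x,u_y\rangle|\le C(1+|x-y|)^{-4}$. We take $w_{xy}:=(1+|x-y|)^{-2}$.
\end{proof}

\subsubsection{The conjecture of Bryc, Dembo and Jiang}

\begin{theorem}\label{th:toeplitz}
The measure $\gamma_T$ has a real analytic density $\rho_T$ on $\R$. The mean spectral measure $\nu_n$ of $T_n$ has a density $\rho_n$, and $\rho_n^{(k)}\to\rho_T^{(k)}$ locally uniformly for every $k\ge0$.
\end{theorem}

\begin{proof}
The odd moments of $\nu_n$ vanish. By Wick's formula and \eqref{eq:cov}, its moment of order $2k$ is exactly the quantity under the limit in \eqref{eq:moments}. Hence $\nu_n\to\gamma_T$ weakly, and
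\[
f_n(z):=\frac1n\Tr\E[(T_n-z)^{-1}]\longrightarrow f(z):=\int\frac{\gamma_T(\dd E)}{E-z},\qquad\im z>0 .
\]
Fix $E_0>0$. By Lemma \ref{le:planewaves} and Theorem \ref{th:main}, there is $\kappa>0$, independent of $n$, such that every $f_n$ extends holomorphically to $\Omega:=\{|\re z|<E_0,\ \im z>-\kappa\}$, with $|f_n|\le1/\kappa$ there. By Vitali's theorem, $f_n$ converges locally uniformly on $\Omega$, and the limit is a holomorphic extension of $f$.

By Stieltjes inversion, the measures $\nu_n$ and $\gamma_T$ have densities $\pi^{-1}\im f_n(E)$ and $\pi^{-1}\im f(E)$ on $(-E_0,E_0)$. These functions are real analytic, and Cauchy's formula gives the convergence of all their derivatives. Since $E_0$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Hankel matrices}
The following argument is a variant of Wegner's \cite{Wegner}. It replaces monotonicity by a lower bound on the $\ell^1$-norm of the gradient of each eigenvalue.

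\begin{theorem}\label{th:hankel}
For every bounded open interval $I$, we have $\gamma_H(I)\le\sqrt{8/\pi}\,|I|$.
\end{theorem}

\begin{proof}
Let $N:=2n+1$, and let $g=(\xi_0,\xi_1,\zeta_1,\dots,\xi_n,\zeta_n)$ be a standard Gaussian vector in $\R^N$. The variables
\[
X_a:=\frac1{\sqrt N}\Big(\xi_0+\sqrt2\sum_{x=1}^n\Big(\xi_x\cos\frac{2\pi ax}N+\zeta_x\sin\frac{2\pi ax}N\Big)\Big),\qquad a\in\mathbb Z/N\mathbb Z,
\]
are independent standard Gaussians. The Hankel matrix $B:=n^{-1/2}(X_{j+k})_{1\le j,k\le n}$ is linear in $g$. By the addition formulas for the sine and the cosine, each coordinate of $g$ multiplies a matrix of rank at most two. The spectrum of $B$ is almost surely simple. Indeed, its discriminant is a polynomial in $g$, which is non-zero because the Hilbert matrix is a Hankel matrix with simple spectrum.

\emph{The gradient of an eigenvalue.} Let $\lambda$ be a simple eigenvalue, with real unit eigenvector $\varphi$, and put $\hat\varphi(x):=\sum_j\varphi_j\ee^{2\pi\ii jx/N}$. Then
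\[
\partial_{\xi_0}\lambda=\frac{\hat\varphi(0)^2}{\sqrt{nN}},\qquad\partial_{\xi_x}\lambda+\ii\,\partial_{\zeta_x}\lambda=\frac{\sqrt2\,\hat\varphi(x)^2}{\sqrt{nN}},\quad1\le x\le n .
\]
Parseval's identity reads $\hat\varphi(0)^2+2\sum_{x=1}^n|\hat\varphi(x)|^2=N$. Therefore
\begin{equation}\label{eq:l1}
\sum_{l=1}^N|\partial_{g_l}\lambda|\ge\frac N{\sqrt{2nN}}\ge1 .
\end{equation}

\emph{Averaging over one coordinate.} Freeze all coordinates except $t=g_l$. The ordered eigenvalues $\lambda_j(t)$ are Lipschitz functions. For $E$ outside the spectrum of $B(0)$, the polynomial $t\mapsto\det(B(t)-E)$ is non-zero and has degree at most two. The dimension of $\ker(B(t)-E)$ is at most the order of vanishing of this polynomial at $t$. By the area formula,
\[
\int\sum_j1_I(\lambda_j(t))\,|\lambda_j'(t)|\,\mu(\dd t)\le\frac1{\sqrt{2\pi}}\int_I\#\{(j,t):\lambda_j(t)=E\}\,\dd E\le\frac{2|I|}{\sqrt{2\pi}} .
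\]
Summing over $l$ and using \eqref{eq:l1}, we obtain
\[
\frac1n\,\E\big[\#\{j:\lambda_j\in I\}\big]\le\frac{2n+1}n\cdot\frac{2|I|}{\sqrt{2\pi}} .
\]
The mean spectral measure of $B$ converges weakly to $\gamma_H$ by \cite{BDJ}. Since $I$ is open, letting $n\to\infty$ proves the theorem.
\end{proof}

\begin{thebibliography}{BCKP88}
\small
\bibitem[AC71]{AC} J.~Aguilar and J.-M.~Combes. A class of analytic perturbations for one-body Schr\"odinger Hamiltonians. \emph{Comm. Math. Phys.} 22 (1971).
\bibitem[Bai99]{Bai} Z.~D.~Bai. Methodologies in spectral analysis of large dimensional random matrices, a review. \emph{Statist. Sinica} 9 (1999).
\bibitem[Bou03]{Bouleau} N.~Bouleau. \emph{Error Calculus for Finance and Physics: The Language of Dirichlet Forms}. De Gruyter, 2003.
\bibitem[BCKP88]{BCKP} A.~Bovier, M.~Campanino, A.~Klein and J.~F.~Perez. Smoothness of the density of states in the Anderson model at high disorder. \emph{Comm. Math. Phys.} 114 (1988).
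\bibitem[BDJ06]{BDJ} W.~Bryc, A.~Dembo and T.~Jiang. Spectral measure of large random Hankel, Markov and Toeplitz matrices. \emph{Ann. Probab.} 34 (2006).
\bibitem[CFS84]{CFS} F.~Constantinescu, J.~Fr\"ohlich and T.~Spencer. Analyticity of the density of states and replica method for random Schr\"odinger operators on a lattice. \emph{J. Stat. Phys.} 34 (1984).
\bibitem[DKM20]{DKM} D.~R.~Dolai, M.~Krishna and A.~Mallick. Regularity of the density of states of random Schr\"odinger operators. \emph{Comm. Math. Phys.} 378 (2020). arXiv:1904.11854.
\bibitem[Don74]{Donoghue} W.~F.~Donoghue. \emph{Monotone Matrix Functions and Analytic Continuation}. Springer, 1974.
\bibitem[DS21]{DS} M.~Duerinckx and C.~Shirley. A new spectral analysis of stationary random Schr\"odinger operators. \emph{J. Math. Phys.} 62 (2021). arXiv:2004.12025.
\bibitem[EMR18]{EMR} M.~Engelmann, J.~S.~M{\o}ller and M.~G.~Rasmussen. Local spectral deformation. \emph{Ann. Inst. Fourier} 68 (2018).
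\bibitem[HM05]{HM} C.~Hammond and S.~J.~Miller. Distribution of eigenvalues for the ensemble of real symmetric Toeplitz matrices. \emph{J. Theoret. Probab.} 18 (2005).
\bibitem[HMP23]{HMP1} R.~Herry, D.~Malicet and G.~Poly. Regularity of laws via Dirichlet forms -- Application to quadratic forms in independent and identically distributed random variables. arXiv preprint, 2023.
\bibitem[HMP24]{HMP2} R.~Herry, D.~Malicet and G.~Poly. Superconvergence phenomenon in Wiener chaoses. \emph{Ann. Probab.} 52 (2024).
\bibitem[L\"ow34]{Loewner} K.~L\"owner. \"Uber monotone Matrixfunktionen. \emph{Math. Z.} 38 (1934).
\bibitem[Mou81]{Mourre} E.~Mourre. Absence of singular continuous spectrum for certain self-adjoint operators. \emph{Comm. Math. Phys.} 78 (1981).
\bibitem[SV11]{SV11} A.~Sen and B.~Vir\'ag. Absolute continuity of the limiting eigenvalue distribution of the random Toeplitz matrix. \emph{Electron. Commun. Probab.} 16 (2011).
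\bibitem[SV13]{SV13} A.~Sen and B.~Vir\'ag. The top eigenvalue of the random Toeplitz matrix and the sine kernel. \emph{Ann. Probab.} 41 (2013).
\bibitem[ST85]{ST} B.~Simon and M.~Taylor. Harmonic analysis on $\mathrm{SL}(2,\R)$ and smoothness of the density of states in the one-dimensional Anderson model. \emph{Comm. Math. Phys.} 101 (1985).
\bibitem[Weg81]{Wegner} F.~Wegner. Bounds on the density of states in disordered systems. \emph{Z. Phys. B} 44 (1981).
\end{thebibliography}

\end{document}
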